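\documentclass[12pt]{amsart}

\usepackage{amssymb,latexsym,mathrsfs}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{defn}{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\def\RR{{\mathbb R}}
\def\ZZ{{\mathbb Z}}
\def\HH{{\mathbb H}}
\def\cS{{\mathscr S}}
\def\cV{{\mathscr V}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title[Hyperplanes in cone-manifolds]{On geodesic hyperplanes in hyperbolic cone-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We describe the closures of geodesic hyperplanes in closed hyperbolic cone-manifolds of dimension at least three, with smooth singular locus and arbitrary cone angles. Every hyperplane is closed or dense, and only finitely many are closed if some cone angle is an irrational multiple of $\pi$. This extends a theorem of Ratner and Shah to hyperbolic structures whose holonomy need not be discrete.
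\end{abstract}

\maketitle

\section{Introduction}\label{S:intro}

We first define the cone-manifolds and hyperplanes that we will work with, give examples, and recall what is known when there are no singularities. Background on cone-manifolds can be found in Cooper-Hodgson-Kerckhoff \cite{CHK} and Hodgson-Kerckhoff \cite{HK}. For unipotent flows and their geometric applications, see Ratner \cite{Ra}, Shah \cite{Sh}, and Morris \cite{Mo}.

\subsection{Hyperplanes in cone-manifolds}

Throughout the paper, $n\geq 3$.

\begin{defn}
A \emph{closed hyperbolic cone-manifold} consists of a closed connected $n$-manifold $\overline M$, a closed submanifold $\Sigma$ of codimension two, and a hyperbolic metric on $M=\overline M\setminus\Sigma$ that near each point of $\Sigma$ has the form
\begin{equation}\label{e:cone}
d\rho^2+\sinh^2\!\rho\,d\theta^2+\cosh^2\!\rho\,ds^2,\qquad \theta\in\RR/\alpha\ZZ .
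\end{equation}
Here $\rho$ is the distance to $\Sigma$, and $ds^2$ is a hyperbolic metric on $\Sigma$ (arclength if $n=3$). The \emph{cone angle} $\alpha>0$ is constant on each component of $\Sigma$.
\end{defn}

{\bf Example.} Let $\Sigma$ be a link with hyperbolic complement in a closed oriented $3$-manifold. Thurston's Dehn filling theorem produces cone structures singular along $\Sigma$ for all sufficiently small cone angles \cite{CHK}. In higher dimensions, the branched covers of Gromov-Thurston \cite{GT} are cone-manifolds whose cone angles are multiples of $2\pi$.

\medskip

The unit tangent bundle $T^1M$ is foliated by the fields of unit normals to totally geodesic hypersurfaces.

\begin{defn}
A \emph{geodesic hyperplane} is a leaf of this foliation. It is \emph{closed} or \emph{dense} if it is so as a subset of $T^1M$. A subset of $T^1M$ is \emph{saturated} if it is a union of hyperplanes.
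\end{defn}

Thus a hyperplane is a totally geodesic hypersurface that has been continued as far as possible without touching $\Sigma$. It may have boundary along $\Sigma$, and it may wind around $\Sigma$ infinitely many times.

In the nonsingular case we have the following consequence of the work of Ratner \cite{Ra} and Shah \cite{Sh}.

\begin{theorem}[Ratner, Shah]\label{T:RS}
If $\Sigma$ is empty, then every geodesic hyperplane is closed or dense.
\end{theorem}

Versions of Theorem~\ref{T:RS} for manifolds of infinite volume were proved by McMullen-Mohammadi-Oh \cite{MMO}, Benoist-Oh \cite{BO}, and Lee-Oh \cite{LO}. Margulis-Mohammadi \cite{MM} (for $n=3$) and Bader-Fisher-Miller-Stover \cite{BFMS} proved that a closed hyperbolic manifold with infinitely many closed hyperplanes is arithmetic.

All of these results concern a quotient of $\HH^n$ by a discrete group, and their proofs use the action of $SO(n,1)^\circ$ on its frame bundle. On a cone-manifold with $\Sigma\neq\emptyset$ this action is only defined locally, and the holonomy group is usually not discrete. We know of no earlier description of the closures of hyperplanes in that situation.

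\subsection{Statement of the main result.}

\begin{theorem}\label{T:main}
Let $M$ be the regular part of a closed hyperbolic cone-manifold of dimension $n\geq3$, and let $X\subseteq T^1M$ be closed and saturated. Then either
\begin{quote}
(i) $X$ is a finite union of closed hyperplanes, or
\newline (ii) $X=T^1M$.
\end{quote}
\end{theorem}

Applying the theorem to the closure of a hyperplane, and to the union of the hyperplanes that miss an open set, gives

\begin{corollary}\label{C:dense}
Every geodesic hyperplane is closed or dense. Every nonempty open subset of $T^1M$ meets all but finitely many hyperplanes.
\end{corollary}

We also obtain a finiteness theorem.

\begin{corollary}\label{C:finite}
If some cone angle is an irrational multiple of $\pi$, then all but finitely many geodesic hyperplanes are dense. In particular, only finitely many are closed.
\end{corollary}

{\em Remark.} There is no assumption on the cone angles in Theorem~\ref{T:main}, but we do use that $\Sigma$ is a submanifold. We do not treat singular loci with vertices, or planes of higher codimension. We also leave open whether the existence of infinitely many closed hyperplanes forces the holonomy to be an arithmetic lattice.

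\subsection{Basis of the proof.}

The outline comes from Margulis' proof of the Oppenheim conjecture \cite{Ma}, as applied to geodesic planes by McMullen-Mohammadi-Oh \cite{MMO}. Two nearby horocycles are sheared apart in order to show that $X$ contains an interval of parallel hyperplanes, and such an interval is then shown to force $X=T^1M$. Shearing arguments in which the transverse translations are only locally defined appear, for moduli spaces of translation surfaces, in Eskin-Marklof-Morris \cite{EMM} and Calta-Wortman \cite{CW}. There $SL(2,\RR)$ still acts globally.

In a cone-manifold, $\Sigma$ can pass between two nearby horocycles long before they have sheared. So we do not follow horocycles. We carry a configuration of hyperplanes along a path on which it shrinks, and then along a different path on which it grows again. This is similar to the exponential drift of Benoist-Quint \cite{BQ} and Eskin-Mirzakhani \cite{EM}. Since the distance to $\Sigma$ is convex near $\Sigma$, the paths can be kept away from the singular locus (Section~\ref{S:safe}).

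The minimal sets of the classical argument are replaced by a maximal configuration (Section~\ref{S:trace}). Discreteness is replaced by a volume count, which supplies two distinct nearby copies of that configuration (Section~\ref{S:sheets}). These are sheared in Section~\ref{S:shear}. Finally, the density of horospheres is replaced by a version of Hopf's argument for flows with singularities, in the spirit of Katok-Strelcyn \cite{KS} (Section~\ref{S:hopf}). The proof is self-contained, and in particular it does not use Theorem~\ref{T:RS}.

\section{Safe paths}\label{S:safe}

We fix a nonempty closed saturated set $X\subseteq T^1M$, and use the same letter for its lift to the universal cover $\widetilde M$. If $\Sigma$ is empty, we put $\rho=\infty$.

\subsection{Developed coordinates}

We realize $\HH^n$ as the future sheet of $\ip xx=-1$ in $\RR^{n,1}$. A vector $\nu$ with $\ip\nu\nu=1$ determines the cooriented hyperplane $P_\nu=\nu^\perp\cap\HH^n$. The group $\Gamma=\pi_1(M)$ acts on $\widetilde M$, and it acts on $\RR^{n,1}$ by holonomy.

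Inside an inner product, a point $x\in\widetilde M$ stands for its image under the developing map. Likewise $d(x,x')$ is the distance between the developed images, and $x\in P_\nu$ means $\ip x\nu=0$. The ball in $\HH^n$ of radius $\rho(x)$ about the image of $x$ lifts isometrically to $\widetilde M$.

Fix $r\in(0,1/10)$ such that the metric has the form \eqref{e:cone} on $\{\rho<10r\}$. A component $T$ of $\{\rho<10r\}\subseteq\widetilde M$ is a \emph{tube}. It determines a positive definite plane $\Pi\subseteq\RR^{n,1}$ such that
$$\sinh\rho(x)=|x_\Pi|\qquad\text{for }x\in T,$$
where $x_\Pi$ is the orthogonal projection of $x$ to $\Pi$. The developing map is a covering from $T$ onto $\{0<|x_\Pi|<\sinh 10r\}$, and $\rho$ is convex along geodesics in $T$.

We call $\Pi^\perp\cap\HH^n$ an \emph{axis}. There are countably many axes. The hyperplane $P_\nu$ contains the axis if $\nu\in\Pi$. Otherwise their intersection is empty or has codimension two in $P_\nu$.

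Each point $x$ defines a Euclidean norm $|v|_x^2=\ip vv+2\ip vx^2$ on $\RR^{n,1}$, and $|\ip v{v'}|\leq|v|_x|v'|_x$. A translation of length $d$ has singular values $e^d,1,\dots,1,e^{-d}$, so
\begin{equation}\label{e:norm}
|v|_{x'}\leq e^{d(x,x')}|v|_x,\qquad |v\wedge v'|_{x'}\leq e^{d(x,x')}|v\wedge v'|_x .
\end{equation}
When a future null vector $w$ has been specified, we write
$$\omega(x)=-\ip xw=|w|_x/\sqrt2 .$$
The sublevel sets of $\omega$ are the horoballs centered at $w$.

\subsection{The planes of $X$ near a point}

Suppose $\ip\nu\nu=1$ and $|\ip x\nu|<\rho(x)$. Then the perpendicular from $x$ to $P_\nu$ lifts to $\widetilde M$. We write $\nu\in X_x$ if the normal vector $\nu$ at the foot of this perpendicular belongs to $X$.

Since $X$ is closed and saturated, we have two properties that will be used constantly. The relation $\nu\in X_x$ is closed in the set of pairs with $|\ip x\nu|<\rho(x)$. It is also unchanged when $x$ moves along a path on which $|\ip x\nu|<\rho(x)$.

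We say that $(x,\nu)\in X$ is \emph{isolated} if $\nu$ is an isolated point of $X_x$. This holds either at every point of a given hyperplane or at none.

\subsection{Steering}

A point or a path in $\widetilde M$ is \emph{safe} for $\nu$ if it develops into $P_\nu$ and lies in $\{\rho\geq r\}$.

\begin{lemma}\label{l:step}
Let $x$ be safe for $\nu$. There is a closed half-space of $T_xP_\nu$ such that the geodesic segment of length $r$ in any direction from this half-space is safe. Furthermore, every hyperplane contains a safe point.
\end{lemma}

\begin{proof}
If $\rho(x)\geq2r$, every direction will do. Otherwise take the unit vectors $e$ with $\ip{x_\Pi}{e_\Pi}\geq0$. While the geodesic $x_t=x\cosh t+e\sinh t$ stays in the tube, we have $|(x_t)_\Pi|\geq|x_\Pi|\cosh t$. This proves the first claim. Applied to a point with $\rho(x)<r$, it also proves the second.
\end{proof}

We call such a segment a \emph{step}. Since $\dim P_\nu\geq2$, two closed half-spaces of $T_xP_\nu$ always share a unit vector. So for any $v\in\RR^{n,1}$ there is a step with $\ip xv\ip ev\geq0$. Along this step $|\ip{x_t}v|$ is nondecreasing, and
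\begin{equation}\label{e:step}
|\ip{x_t}v|\geq|\ip xv|\cosh t .
\end{equation}

\begin{lemma}\label{l:grow}
For every $\Lambda>0$ there is a number $L(\Lambda)$ with the following property. If $x$ is safe for $\nu$ and $v\perp\nu$, then some safe path of length at most $L(\Lambda)$ joins $x$ to a point $x'$ with $|\ip{x'}v|\geq\Lambda|v|_x$.
\end{lemma}

\begin{proof}
Write $v=-\ell x+v_0$, with $\ell=\ip xv$ and $v_0\in T_xP_\nu$. Then $|v|_x^2=\ell^2+|v_0|^2$. If $|\ell|<\frac12|v_0|\tanh r$, take a step in one of the directions $\pm v_0$. It ends at a point where $|\ip{\cdot}v|\geq\frac12|v_0|\sinh r$. So after at most one step we have $|\ip\cdot v|\geq c|v|_x$, with $c>0$ depending only on $r$. Now apply \eqref{e:step} repeatedly.
\end{proof}

The next lemma provides safe paths on which a null vector $w$ grows at essentially the maximal rate, while a second prescribed vector $u$ keeps up with it.

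\begin{lemma}\label{l:escape}
There are constants $L,\lambda>0$ and $C_1\geq e^L$ with the following property. Let $x$ be safe for $\nu$, let $w\perp\nu$ be a future null vector, and let $u\perp\nu$ be nonzero. Then there is a unit speed safe path $\gamma:[0,\infty)\to\widetilde M$ starting at $x$ such that
\begin{quote}
(i) $e^{d(x,\gamma(t))}\leq C_1\,\omega(\gamma(t))/\omega(x)$ for all $t$,
\newline (ii) $\omega(\gamma(t'))\leq\min\{1,C_1e^{-\lambda(t-t')}\}\,\omega(\gamma(t))$ for $L\leq t'\leq t$,
\newline (iii) $\dfrac{|\ip{\gamma(t)}u|}{\omega(\gamma(t))}\geq\dfrac{|u|_x}{C_1\,\omega(x)}$ for $t\geq L$.
\end{quote}
\end{lemma}

\begin{proof}
From any safe point $x_1$ we can take infinitely many steps that satisfy \eqref{e:step} for $v=w$. Call this a \emph{climb}. Along a climb $\omega$ increases, and it gains a factor of at least $\cosh r$ in each step.

Use the upper half-space model of $P_\nu$ with $w$ at infinity, scaled so that $x_1$ has height $1$. The height of a point $x'$ is then $\omega(x_1)/\omega(x')$. The Euclidean lengths of the steps decrease geometrically, so the whole climb has bounded Euclidean length. By the distance formula in the half-space, there is a constant $C_0\geq1$ with
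\begin{equation}\label{e:climb}
e^{d(x_1,x')}\leq C_0\,\omega(x')/\omega(x_1)
\end{equation}
for every point $x'$ of the climb.

Let $\Lambda=12C_0^2$. We claim that a safe path of bounded length joins $x$ to a point $x_1$ at which $\ell=\ip{x_1}u$ and $\omega_1=\omega(x_1)$ satisfy
\begin{equation}\label{e:align}
|\ell|\geq c|u|_x,\qquad \ell^2\geq\Lambda^2|\ip uu|,\qquad |\ell|\,\omega_1\geq\Lambda|\ip uw| ,
\end{equation}
where $c>0$ is a constant.

If $\ip uw=0$, this follows from Lemma~\ref{l:grow}, because $|u|_x^2\geq|\ip uu|$. Otherwise $u$ and $w$ span a Lorentzian plane. Since $n\geq3$, there is a unit spacelike vector $z$ orthogonal to $u$, $w$ and $\nu$. Apply Lemma~\ref{l:grow} first to $z$, with a large constant, and then to $u$, with the constant $\Lambda$. The first two inequalities of \eqref{e:align} then hold. The second path has length at most $L(\Lambda)$, so if the first constant was large enough, we still have $|\ip{x_1}z|\geq\Lambda+1$.

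Put $p=|\ell|\omega_1/|\ip uw|$. The projection of $x_1$ to the span of $u$ and $w$ has self-product $2a\ell-a^2\ip uu$, where $a=-\omega_1/\ip uw$. This self-product is at most $-\ip{x_1}z^2$. Hence
$$(\Lambda+1)^2\leq 2p+p^2/\Lambda^2\leq(p+1)^2 ,$$
so $p\geq\Lambda$. This proves the claim.

Let $\gamma$ be the path to $x_1$, followed by a climb, and let $L$ bound the length of the first part. Then (i) and (ii) hold for suitable $C_1$ and $\lambda$.

For (iii), write $u=bw+u'$ with $b=-\ell/\omega_1$. Then $u'\perp x_1$, and \eqref{e:align} gives
$$|u'|_{x_1}^2=\ip uu-2b\ip uw\leq3\ell^2/\Lambda=(b\,\omega_1/2C_0)^2 .$$
By \eqref{e:norm} and \eqref{e:climb}, we have $|\ip{x'}{u'}|\leq\frac12|b|\,\omega(x')$ on the climb. Therefore
$$\frac{|\ip{x'}u|}{\omega(x')}\geq\frac{|b|}2\geq\frac{c\,|u|_x}{2e^L\omega(x)} ,$$
and (iii) follows after enlarging $C_1$.
\end{proof}

From now on, $\delta=r/(100C_1)$.

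\section{Traces}\label{S:trace}

\begin{defn}
A \emph{state} is a triple $y=(x,\nu,w)$, where $x$ is safe for $\nu$, and $w\perp\nu$ is a future null vector with $\omega(x)\leq\delta$. We call $\omega(x)$ the \emph{size} of $y$. The \emph{trace} of $y$ is the closed set
$$F(y)=\{\,s\in[-1,1]\mid \nu+sw\in X_x\,\}.$$
\end{defn}

The hyperplanes $P_{\nu+sw}$ are parallel, with a common point $w$ at infinity. To \emph{move} a state is to move $x$ along a safe path on which $\omega\leq\delta$, keeping $\nu$ and $w$ fixed. This does not change the trace, because $|\ip x{\nu+sw}|\leq\delta<r$ along the path. Note also that if $y_j\to y$, $s_j\in F(y_j)$ and $s_j\to s$, then $s\in F(y)$.

A state is \emph{anchored} if it has size $\delta$ and there is a safe path $\gamma:[0,\infty)\to\widetilde M$ of speed at most one, starting at $x$, with
\begin{equation}\label{e:anchor}
\omega(\gamma(t))\leq\delta\min\{1,C_1e^{-\lambda t}\}.
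\end{equation}
Since $\Gamma$ acts cocompactly on $\{\rho\geq r\}$, the Arzel\`a-Ascoli theorem shows that the set of anchored states is compact modulo $\Gamma$.

Take a sequence of states whose sizes tend to $0$, and move each along a path from Lemma~\ref{l:escape} until it has size $\delta$. By part (ii) of that lemma, applied to the reversed paths, every limit modulo $\Gamma$ of the resulting states is anchored. The following lemma computes what happens to nearby planes of $X$ in this process.

\begin{lemma}\label{l:project}
Let $(x_j,\nu_j,w_j)$ be states whose sizes $\omega_j$ tend to $0$, and let $u_j\perp\nu_j$ be nonzero. After passing to a subsequence, there are an anchored state $y$ and linear functionals $f_j$ on $\RR^{n,1}$ such that
$$f_j(w_j)=1,\qquad |f_j(v)|\leq\frac{C_1|v|_{x_j}}{\omega_j},\qquad |f_j(u_j)|\geq\frac{|u_j|_{x_j}}{C_1\omega_j},$$
and such that the following holds. If $\nu_j+v_j\in X_{x_j}$, $|v_j|_{x_j}\leq10\omega_j$, and $f_j(v_j)\to s\in[-1,1]$, then $s\in F(y)$.
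\end{lemma}

\begin{proof}
Follow the path given by Lemma~\ref{l:escape} to the point $x_j'$ at which $-\ip{x_j'}{w_j}=\delta$, and put
$$f_j(v)=\ip{x_j'}v/\ip{x_j'}{w_j}.$$
The stated bounds follow from \eqref{e:norm} and parts (i) and (iii) of that lemma. After passing to a subsequence and translating by $\Gamma$, the states $(x_j',\nu_j,w_j)$ converge to an anchored state $y=(x,\nu,w)$.

Along the $j$-th path we have $|\ip\cdot{\nu_j+v_j}|\leq10C_1\delta<r$. Thus $\nu_j+v_j\in X_{x_j'}$. By \eqref{e:norm},
$$|v_j\wedge w_j|_{x_j'}\leq\frac{C_1\delta}{\omega_j}\cdot10\omega_j\cdot\sqrt2\,\omega_j\longrightarrow0 .$$
So $v_j$ differs from a multiple of $w_j$ by a vector that tends to $0$. Applying $f_j$ shows that $v_j\to sw$. Therefore $\nu+sw\in X_x$.
\end{proof}

\begin{lemma}\label{l:two}
If $X$ has a point that is not isolated, then the trace of some anchored state contains $0$ and a number $s_0$ with $0<|s_0|\leq1/2$.
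\end{lemma}

\begin{proof}
By Lemma~\ref{l:step}, there are a safe point $x$ for some $\nu\in X_x$, and nonzero vectors $v_j\to0$ with $\nu+v_j\in X_x$. Choose future null vectors $w_j\perp\nu$ with $\omega_j=2C_1|v_j|_x$, and let $u_j$ be the projection of $v_j$ to $\nu^\perp$. Since $\ip{v_j}\nu=-\frac12\ip{v_j}{v_j}$, we have $|v_j-u_j|_x=O(\omega_j^2)$.

In Lemma~\ref{l:project} we then have
$$\tfrac12\geq|f_j(v_j)|\geq\tfrac12C_1^{-2}-o(1).$$
Let $s_0$ be a limit point of $f_j(v_j)$. It belongs to $F(y)$, and so does $0=f_j(0)$.
\end{proof}

From here until the end of Section~\ref{S:hopf}, we assume that $X$ has a point that is not isolated.

By compactness, the union of any chain of traces of anchored states is contained in the trace of an anchored state. So Zorn's lemma lets us fix a set
$$F\supseteq\{0,s_0\}$$
that is \emph{maximal} among the traces of anchored states. We let $\cS$ be the set of all states whose trace contains $F$. It is closed, and it is preserved by $\Gamma$ and by moves. By \eqref{e:anchor}, it contains states of arbitrarily small size.

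\section{Infinitely many sheets}\label{S:sheets}

The \emph{sheet} of a state $(x,\nu,w)$ is the set of states $(x',\nu,w)$ with $x'$ in the lifted ball of radius $r/2$ about $x$. We say that a set of states has \emph{finite type} if it is covered by the $\Gamma$-translates of finitely many sheets. We write $\cS[\varepsilon',\varepsilon]$ for the set of states in $\cS$ whose size lies in $[\varepsilon',\varepsilon]$.

\begin{proposition}\label{p:sheets}
For every $\varepsilon\in(0,\delta]$ there is an $\varepsilon'\in(0,\varepsilon)$ such that $\cS[\varepsilon',\varepsilon]$ does not have finite type.
\end{proposition}

\begin{proof}
Suppose that $\cS[\varepsilon',\varepsilon]$ has finite type for every $\varepsilon'$.

To a state with $\rho(x)=r$ we attach the number $|w_\Pi|$, where $\Pi$ is the plane of the tube that contains $x$. This number is $\Gamma$-invariant, and it takes at most one value on each sheet. So it takes finitely many values on the states of $\cS$ of size $\varepsilon/2$. Choose $\kappa\in(0,\varepsilon/2)$ such that $2\kappa$ is smaller than each of the nonzero values.

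Given a state $(x,\nu,w)$, consider the geodesic of $P_\nu$ that comes from $w$ and passes through $x$. It is given by
$$x(t)=e^t\Big(x-\frac w{2\omega(x)}\Big)+e^{-t}\frac w{2\omega(x)} ,$$
and $\omega(x(t))=e^t\omega(x)$. Call $x$ \emph{generic} if this geodesic of $\HH^n$ meets no axis, except possibly axes that are contained in $P_\nu$. For fixed $\nu$ and $w$, almost every point of $P_\nu$ is generic.

\smallskip

{\em Claim.} Suppose a generic geodesic enters $\{\rho<r\}$ at a point $p$ with $(p,\nu,w)\in\cS$ and $\omega(p)\leq\kappa$. Then it leaves $\{\rho<r\}$ at a point $q$ with $(q,\nu,w)\in\cS$ and $\omega(q)<\varepsilon/2$.

\smallskip

If $w_\Pi=0$, then $x(t)_\Pi$ grows like $e^t$, and the geodesic would not be entering. Using \eqref{e:norm} to compare $p$ with its foot on the axis, we get
\begin{equation}\label{e:wpi}
0<|w_\Pi|\leq e^r\sqrt2\,\omega(p)\leq2\kappa .
\end{equation}
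Let $Q\subseteq P_\nu$ be a hyperbolic plane that contains the geodesic, and let
$$D=\{\,z\in Q\mid |z_\Pi|\leq\sinh r\,\}.$$
This is a closed convex set. The geodesic passes through its interior, and $p$ lies on its boundary.

Each of the two arcs of $\partial D$ that leave $p$ lifts to a safe path in the tube, on which $\rho=r$. Neither arc can reach the level $\omega=\varepsilon/2$. Indeed, at the first such point we would have a state of $\cS$ that satisfies \eqref{e:wpi}, contrary to the choice of $\kappa$.

Neither arc can be unbounded. The only point at infinity of the horoball $\{\omega<\varepsilon/2\}$ is $w$, and if $w$ were a limit of points with $|z_\Pi|=\sinh r$, then $w_\Pi$ would vanish. Thus $\partial D$ is a closed curve, and $D$ is compact.

It follows that the geodesic misses the axis of the tube. Otherwise, by genericity, the axis would be a hyperplane of $P_\nu$, and $D$ would contain a complete line.

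The geodesic therefore cuts $D$ along a chord $pq$, and one of the two halves of $D$ is disjoint from the axis. That half lifts to the tube. So the chord and one of the arcs of $\partial D$ end at the same point $q\in\widetilde M$. Moving the state along this arc proves the claim.

\smallskip

Now take a state $(x,\nu,w)\in\cS$ whose size $\omega_0$ is much smaller than $\kappa$. By Lemma~\ref{l:step}, it can be moved to every point of a half-ball of radius $r$ in $P_\nu$. This half-ball contains a ball $B$ that embeds in $M$ and whose volume is bounded below independently of $\omega_0$.

Follow the geodesic of a generic point of $B$. Outside $\{\rho<r\}$ this is a move, and the claim takes care of each passage through $\{\rho<r\}$ that begins while $\omega\leq\kappa$. So the geodesic reaches a state of $\cS[\kappa,\varepsilon/2]$. By Lemma~\ref{l:step}, at least one of the two directions along the geodesic is then safe for time $r$. Hence the geodesic spends time at least $r$ in $\cS[\kappa/2,\varepsilon]$. It does so during the time interval
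$$\big[\log(\kappa/4\omega_0),\ \log(2\varepsilon/\omega_0)\big],$$
whose length does not depend on $\omega_0$.

By Fubini's theorem, there is a time $t$ in this interval at which a definite proportion of $B$ is carried into $\cS[\kappa/2,\varepsilon]$. The map $(x,\nu,w)\mapsto(x(t),\nu,w)$ is injective modulo $\Gamma$, and it multiplies the $(n-1)$-dimensional volume in the variable $x$ by $e^{(n-2)t}$. Letting $\omega_0\to0$, we find that $\cS[\kappa/2,\varepsilon]$ has infinite volume modulo $\Gamma$. This is impossible for a set of finite type.
\end{proof}

\begin{lemma}\label{l:pair}
There are an anchored state $y=(x,\nu,w)$ with $F(y)=F$, and states $(x_j,\nu_j,w_j)\in\cS$ converging to $y$, such that $(\nu_j,w_j)\neq(\nu,w)$ for all $j$.
\end{lemma}

\begin{proof}
Let $\varepsilon_j=\delta e^{-L-j}$, and take $\varepsilon_j'$ from Proposition~\ref{p:sheets}. Move each state of $\cS[\varepsilon_j',\varepsilon_j]$ along a path from Lemma~\ref{l:escape} until it has size $\delta$. Let $E_j\subseteq\cS$ be the set of resulting states.

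For fixed $j$, these paths have bounded length. The points that can be reached from a compact set by safe paths of bounded length form a relatively compact subset of $\widetilde M$. So if $E_j$ had finite type, then $\cS[\varepsilon_j',\varepsilon_j]$ would as well. We can therefore choose $y_j\in E_j$ outside all the $\Gamma$-translates of the sheets of $y_1,\dots,y_{j-1}$.

After passing to a subsequence and translating, the $y_j$ converge to an anchored state $y=(x,\nu,w)$. We have $F(y)\supseteq F$, and so $F(y)=F$ by maximality. Among the $y_j$ that are close to $y$, at most one has $(\nu_j,w_j)=(\nu,w)$, since two such states would lie in each other's sheets.
\end{proof}

\section{Shearing: the trace contains an interval}\label{S:shear}

\begin{lemma}\label{l:shear}
For every $\eta\in(0,1)$ there is an affine map $\varphi(s)=s+a+bs$ such that
$$0<\max\{|a|,|b|\}\leq C_1\eta\qquad\text{and}\qquad\varphi(F)\cap[-1,1]\subseteq F .$$
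\end{lemma}

\begin{proof}
Take $y$ and $(x_j,\nu_j,w_j)$ from Lemma~\ref{l:pair}, and let $\gamma$ be a path that anchors $y$. Put $A_j=\nu_j-\nu$ and $B_j=w_j-w$. For large $j$ and all $s\in F$, the set $X_x$ contains both
\begin{equation}\label{e:two}
\nu+sw\qquad\text{and}\qquad \nu+A_j+s(w+B_j).
\end{equation}
We measure the separation of these two configurations by
$$R_j(t)=\frac{\max\{|A_j|_{\gamma(t)},\,|B_j|_{\gamma(t)}\}}{\omega(\gamma(t))}.$$
The functions $R_j$ are continuous and positive, and they tend to $0$ uniformly on compact intervals. As long as $R_j\leq\eta$, the vectors \eqref{e:two} have inner product at most $3\delta$ with $\gamma(t)$ in absolute value. So they remain in $X_{\gamma(t)}$.

Suppose first that, for some large $j$, we have $R_j(t)<\eta$ for all $t$. Then the norms of $A_j$, $B_j$ and $w$ all tend to $0$ along $\gamma$. So $A_j$ and $B_j$ are null or zero, and they are orthogonal to $w$. That is, $A_j=aw$ and $B_j=bw$, with $0<\max\{|a|,|b|\}<\eta$. By \eqref{e:two}, the set $\varphi(F)\cap[-1,1]$ is contained in $F(y)=F$.

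Otherwise, for all large $j$ there is a first time $t_j$ with $R_j(t_j)=\eta$, and $t_j\to\infty$. The states $(\gamma(t_j),\nu,w)$ have sizes $\omega_j\to0$. We measure norms at $\gamma(t_j)$. Since $\ip{\nu_j}{\nu_j}=1$ and $w_j\perp\nu_j$, we have
$$\ip{A_j}\nu=-\tfrac12\ip{A_j}{A_j},\qquad\ip{B_j}\nu=-\ip{w+B_j}{A_j},$$
and both of these are $O(\omega_j^2)$. Let $u_j$ be the projection to $\nu^\perp$ of the longer of $A_j$ and $B_j$. It has norm $(\eta+o(1))\omega_j$.

Apply Lemma~\ref{l:project}, and pass to a further subsequence so that $f_j(A_j)\to a$ and $f_j(B_j)\to b$. Then
$$\eta/C_1\leq\max\{|a|,|b|\}\leq C_1\eta .$$
For $s\in F$, the vectors $sw$ and $A_j+s(w+B_j)$ have norm at most $4\omega_j$. Their images under $f_j$ tend to $s$ and $\varphi(s)$. So the lemma produces an anchored state whose trace contains both $F$ and $\varphi(F)\cap[-1,1]$. By maximality, this trace is $F$.
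\end{proof}

\begin{proposition}\label{p:interval}
The set $F$ contains an interval of positive length.
\end{proposition}

\begin{proof}
Take maps $\varphi_k$ from Lemma~\ref{l:shear} with $m_k=\max\{|a_k|,|b_k|\}\to0$. After passing to a subsequence, $(\varphi_k(s)-s)/m_k$ converges to a nonzero affine function of $s$. This function is nonzero at one of the points $0$ and $s_0$. Call that point $s_1$.

On a fixed interval $J\subseteq(-1,1)$ about $s_1$, and for large $k$, the map $\varphi_k$ moves every point in the same direction, by an amount comparable to $m_k$. The forward orbit of $s_1$ under $\varphi_k$ stays in $F$ until it leaves $J$. So $F$ is $O(m_k)$-dense in one side of $J$. Since $F$ is closed, it contains that side.
\end{proof}

\section{An interval of planes: the Hopf argument}\label{S:hopf}

In this section we prove

\begin{proposition}\label{p:all}
If $X$ has a point that is not isolated, then $X=T^1M$.
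\end{proposition}

\subsection{Stable segments}

Let $\cV$ be the bundle over $M$ of triples $(x,e,\nu)$, where $e$ and $\nu$ are orthonormal tangent vectors at $x$. Let $\pi(x,e,\nu)=(x,e)$. The geodesic flow $g_t$ moves $(x,e)$ and carries $\nu$ along by parallel transport. It preserves the closed set
$$\widehat X=\{\,(x,e,\nu)\in\cV\mid(x,\nu)\in X\,\}.$$
Writing $w=x+e$, we define a local flow $h_s(x,e,\nu)=(x_s,e_s,\nu_s)$ by
$$x_s=x+s\nu+\tfrac12s^2w,\qquad e_s=w-x_s,\qquad\nu_s=\nu+sw .$$
It moves the base point at unit speed, and locally $g_th_s=h_{se^{-t}}g_t$.

We will use the following estimate. For $0<\varepsilon<1$ and an integer $k\geq0$, consider the unit vectors whose geodesic is defined up to some time in $[k,k+1]$ at which $\rho\leq\varepsilon$. Then
\begin{equation}\label{e:tube}
\text{these vectors have Liouville measure at most }C\varepsilon,
\end{equation}
where $C$ does not depend on $k$. Indeed, at the preceding multiple of $\varepsilon$ the geodesic lies in $\{\rho\leq2\varepsilon\}$. This set has volume $O(\varepsilon^2)$, and there are $O(1/\varepsilon)$ multiples to consider.

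In particular, almost every geodesic is complete. By Poincar\'e recurrence, almost every orthonormal frame is recurrent under the frame flow. Rotations that fix $e$ commute with the frame flow. So for almost every $(x,e)$, every point of $\pi^{-1}(x,e)$ is recurrent under $g_t$.

\begin{lemma}\label{l:hopf}
Let $\Omega\subseteq\cV$ be a submanifold, and let $I$ be a compact interval. Suppose that $(z,s)\mapsto\pi(h_sz)$ is defined, and is a submersion, on a neighborhood of $\Omega\times I$ in $\Omega\times\RR$. Then the following holds for almost every $z\in\Omega$. There are only finitely many $s\in I$ for which the forward geodesic of $h_sz$ hits $\Sigma$. On each of the complementary intervals, either all or none of the points $h_sz$ belong to $\widehat X$.
\end{lemma}

\begin{proof}
The statement is local in $z$. So we may assume that the submersion sends Lebesgue measure on $\Omega\times I$ to a measure that is bounded by a multiple of Liouville measure. Let $N_k(z)$ be the number of $s\in I$ for which the geodesic of $h_sz$ hits $\Sigma$ at a time in $(k,k+1]$.

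Suppose $s'$ is such a parameter and $\varepsilon$ is small. Let $t'$ be the first time $t$ at which $\rho(g_th_{s'}z)=2\varepsilon e^{-t}$. Then $t'\in(k,k+1)$. For $|s-s'|\leq\varepsilon$ and $t\leq t'$, we have
\begin{equation}\label{e:stable}
g_th_sz=h_{(s-s')e^{-t}}\,g_th_{s'}z ,
\end{equation}
because the right side is defined throughout this range. So at time $t'$ the geodesic of $h_sz$ is within $3\varepsilon e^{-k}$ of $\Sigma$.

Thus, if $m_k(z,\varepsilon)$ is the measure of the set of $s\in I$ whose geodesic comes within $3\varepsilon e^{-k}$ of $\Sigma$ during $[k,k+1]$, then
$$N_k(z)\leq\liminf_{\varepsilon\to0}m_k(z,\varepsilon)/\varepsilon .$$
By Fatou's lemma and \eqref{e:tube}, the integral of $N_k$ over $\Omega$ is $O(e^{-k})$. Therefore $\sum_kN_k(z)$ is finite for almost every $z$.

For almost every $z$, it is also true that $h_sz$ is recurrent for almost every $s$. On a complementary interval all the forward geodesics are complete, so \eqref{e:stable} holds for all $s,s'$ in the interval and all $t\geq0$. Suppose $h_{s'}z\in\widehat X$ and $h_sz$ is recurrent. Along the return times of $h_sz$, the points $g_th_{s'}z\in\widehat X$ converge to $h_sz$. So $h_sz\in\widehat X$ for almost every $s$ in the interval. Since $\widehat X$ is closed, the same holds for every $s$ in the interval.
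\end{proof}

\subsection{$X$ has positive measure}

By Proposition~\ref{p:interval}, there are a state $(x_0,\nu_0,w_0)$ and an open interval $J$ such that $\nu_0+\sigma w_0\in X_{x_0}$ for all $\sigma\in J$. The hyperplanes $P_{\nu_0+\sigma w_0}$, for $\sigma\in\RR$, foliate $\HH^n$. Let $\nu(x)=\nu_0+\sigma(x)w_0$ be the normal to the one through $x$.

Consider the triples $(x,e,\nu(x))$ with $x$ in the lifted ball of radius $r/2$ about $x_0$, with $\sigma(x)\in J$, and with $\ip{x+e}{w_0}\neq0$. They form a submanifold of $\widehat X$. Let $\Omega$ be a small, relatively compact, nonempty open subset of it.

The map $\pi$ embeds $\Omega$ as an open subset of the hypersurface $\ip e{\nu(x)}=0$. Along the flow $h_s$, at a point of $\Omega$, we have $\dot x=\nu$, $\dot e=-\nu$, and $\dot\sigma=-1/\ip x{w_0}$. Hence
$$\frac d{ds}\ip e{\nu(x)}=-\frac{\ip{x+e}{w_0}}{\ip x{w_0}}\neq0 .$$
So Lemma~\ref{l:hopf} applies to $\Omega$ and a small interval $I$ about $0$.

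Each axis is contained in at most one of the hyperplanes $P_{\nu_0+\sigma w_0}$, because $\Pi$ contains no null vector. In a hyperplane that contains no axis, almost every geodesic misses all the axes. So almost every $z\in\Omega$ has a complete forward geodesic. For almost every $z$, the lemma now gives $h_sz\in\widehat X$ for all sufficiently small $s$. That is,
$$\nu+sw\in X_{x_0},\qquad w=x+e,$$
for a set of pairs $(z,s)$ of positive measure.

For $s\neq0$, the map $(z,s)\mapsto\nu+sw$ is a submersion to the $n$-dimensional space of cooriented hyperplanes. Indeed, varying $s$ and $e$ gives $n-1$ independent vectors orthogonal to $w$. Varying $\sigma$ gives a vector whose inner product with $w$ is $\ip{w_0}w\neq0$. Therefore $X_{x_0}$ has positive measure, and so does $X$.

\subsection{$X$ has full measure}

Let $\chi$ be the indicator function of $\widehat X$. We apply Lemma~\ref{l:hopf} again, now to a small open set $\Omega\subseteq\cV$ and a small interval $I$ about $0$.

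We use $(\nu,w,x)$ as coordinates on $\Omega$, where $w=x+e$ and $x$ varies in the horosphere $\{\ip xw=-1\}$ of $P_\nu$. The value $\chi(h_sz)$ depends only on the hyperplane $\nu+sw$. In particular, it does not depend on $x$.

The pairs $(\nu,w)$ form a manifold of dimension $2n-1$. Those for which some $\nu+sw$ lies in a given plane $\Pi$ form a family of dimension $n+1$, and $n+1<2n-1$. So for almost every $(\nu,w)$, none of the hyperplanes $P_{\nu+sw}$ contains an axis, and the conclusion of Lemma~\ref{l:hopf} holds for almost every $x$.

Fix such a pair, and let $s'\in I$. As $x$ varies, the geodesic of $h_{s'}z$ runs through an open set of the geodesics of $P_{\nu+s'w}$ that tend to $w$. Almost all of these miss every axis. Choosing $x$ accordingly, we see that $s\mapsto\chi(h_sz)$ is constant near $s'$. Hence it is constant on $I$.

Now lift $\chi$ to the orthonormal frame bundle of $M$, on which $\mathfrak{so}(n,1)$ acts by vector fields. The elements that annihilate $\chi$, in the sense of distributions, form a subalgebra. This subalgebra contains $\mathfrak{so}(n-1,1)$, because $X$ is saturated. We have just shown that it contains the generator of $h_s$, which does not lie in $\mathfrak{so}(n-1,1)$.

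The quotient $\mathfrak{so}(n,1)/\mathfrak{so}(n-1,1)\cong\RR^{n-1,1}$ is irreducible, so the subalgebra is all of $\mathfrak{so}(n,1)$. Thus $\chi$ is locally constant almost everywhere. Since $T^1M$ is connected and $X$ has positive measure, $X$ is conull. As $X$ is closed, this completes the proof of Proposition~\ref{p:all}.

\section{Isolated planes: closed hyperplanes}\label{S:closed}

\begin{proof}[Proof of Theorem~\ref{T:main}]
Suppose $X\neq T^1M$. By Proposition~\ref{p:all}, every point of $X$ is isolated. So near each of its points, $X$ coincides with a single plaque of the foliation. Thus $X$ is a closed submanifold of $T^1M$ whose components are hyperplanes, and each of these is closed. By Lemma~\ref{l:step}, every component meets the compact part of $T^1M$ over $\{\rho\geq r\}$. Hence there are only finitely many components.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:finite}]
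Fix a tube about a component of $\Sigma$ whose cone angle $\alpha$ is an irrational multiple of $\pi$. Consider the pairs $(x,\nu)$, with $x$ in this tube, such that $P_\nu$ meets the axis within distance $r$ of $x$, and such that $\nu$ lies in neither $\Pi$ nor $\Pi^\perp$. Their image in $T^1M$ has nonempty interior. By Corollary~\ref{C:dense}, all but finitely many hyperplanes contain such a pair.

Since $\nu\notin\Pi$, a small loop in $P_\nu$ around its intersection with the axis links the axis once. Going $m$ times around this loop changes $\theta$ by $2\pi m$. So the hyperplane through $(x,\nu)$ contains the image of $(x,\nu)$ under the rotation $\theta\mapsto\theta+2\pi m$ of \eqref{e:cone}, for every $m\in\ZZ$.

Modulo $\alpha$, these include arbitrarily small nontrivial rotations. Each of those moves $P_\nu$, because $\nu\notin\Pi^\perp$. So $(x,\nu)$ is not an isolated point of the closure of its hyperplane. By Proposition~\ref{p:all}, that hyperplane is dense.
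\end{proof}

\end{document}
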